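\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{con}{Construction}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\g}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\dv}{\mathsf{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[2]{\left\langle #1 , #2 \right\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\title{Monotone expansion via counting}
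\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Bourgain and Yehudayoff
that explicit continuous monotone expanders exist.
The maps come from the matrices in $\SL_2(\R)$ that are close to the identity
and have a fixed large prime as denominator.
For these matrices, the divisor bound takes the place of
the product theorem and of all additive combinatorics.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Monotone expanders are expander graphs whose edges are covered by
a bounded number of increasing partial maps.
They give dimension expanders over every field \cite{DS}
and expanders of bounded page number \cite{DW}.
Bourgain and Yehudayoff \cite{BY}, carrying out a plan of Bourgain \cite{B},
constructed them by discretizing the following object.

Let $\Psi$ be a finite family of smooth, strictly increasing maps from $[0,1]$ to $[0,1]$,
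and write $\Psi(A) = \bigcup_{\psi \in \Psi} \psi(A)$.
Call $\Psi$ a {\em continuous monotone expander} with constant $c_0>0$ if
$$|\Psi(A)| \geq (1+c_0)|A|$$
whenever $A \subset [0,1]$ is measurable and $|A| \leq 1/2$.
The purpose of this text is to give a simple proof of their main theorem.

\setcounter{theorem}{-1}
\begin{theorem}
\label{thm: main}
For every $0<\eta \leq 1/5$ there is an explicit continuous monotone expander $\Psi$,
with constant $c_0 = \eta/5$, all of whose maps satisfy
$$\norm{\psi - \id}_\infty \leq \eta \quad \text{and} \quad \norm{\psi'-1}_\infty \leq \eta .$$
\end{theorem}

Each map is a ratio of two affine functions with integer coefficients,
and the coefficients are listed by a simple rule.
So $\Psi$ is explicit in the sense of \cite{BY}:
it has a finite description, and its maps send rationals to rationals
in time polynomial in the length of the input.

The proof in \cite{BY} follows the method of Bourgain and Gamburd \cite{BG}.
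Its main step shows that a certain random walk on $\SL_2(\R)$ quickly becomes flat.
That step uses a non-commutative Balog--Szemer\'edi--Gowers theorem
and a product theorem for $\SL_2(\R)$,
which in turn rests on the discretized ring theorem.
The generators are found using the strong Tits alternative.
Boutonnet, Ioana and Salehi Golsefidy \cite{BISG} extended the result,
non-explicitly, to all dense subgroups of connected simple Lie groups
that have algebraic entries.
They avoid the strong Tits alternative but rely on the product theorem of de Saxc\'e \cite{dS}.
We know of no earlier proof without a product theorem,
even for discrete monotone expanders (see also \cite{D}).

We use none of these results.
The price is that the argument applies only to a special set of generators.
Besides basic Hilbert space theory (Plancherel's theorem and the spectral theorem),
we quote two textbook facts:
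the formula \eqref{eqn: haar} for Haar measure, and the divisor bound \eqref{eqn: divisor}.

Several ideas are borrowed.
From \cite{BY} we take the M\"obius action,
the restricted spectral gap and its proof by flatness and mixing,
the use of translations for coarse scales,
and the pigeonhole argument that brings generators close to the identity.
Proving a spectral gap from an upper bound on the number of lattice points
is the method of Sarnak and Xue \cite{SX}.
The closest precedents for our use of it are the elementary spectral gap in $\mathsf{SU}(2)$
of Gamburd, Jakobson and Sarnak \cite{GJS},
and the treatment in \cite{DSV} of the graphs of Lubotzky, Phillips and Sarnak \cite{LPS}.
Our contribution is to make this method work for monotone expansion.

The proof has four steps.

{\em (i) Many generators.}
Let $p$ be a large prime.
We find order $p$ integer matrices of determinant $p$ that are close to each other.
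Their quotients $s^{-1}t$ are close to the identity and define a random walk on $\SL_2(\R)$.
Reduction modulo $p$ shows that this walk behaves like a walk on a tree.

{\em (ii) Flatness.}
The number of generators is, up to a constant,
as large as their denominator allows.
The walk is therefore spread over so many of the available rational matrices
that it cannot concentrate anywhere unless these matrices do.
The divisor bound shows that they do not.

{\em (iii) One scale.}
Averaging over a flat measure nearly annihilates a function that oscillates at a small scale.
This follows from Plancherel's theorem, applied to the affine subgroup.

{\em (iv) All scales.}
The bound in (iii) decays geometrically with the scale,
so it can be summed after applying a spectral projection.
The result is a restricted spectral gap, which implies expansion.

\section{The family of maps}
\label{sec: family}

\begin{notation}
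Throughout, $0 < \eps \leq 1/100$ and $p$ is a prime with
$$p \geq \eps^{-C_0},$$
where $C_0$ is a large (effective) universal constant.
The words ``as $p$ is large'' indicate a requirement on $C_0$.
We write $X \lesssim Y$, or $Y \gtrsim X$, for $X \leq CY$ with $C$ universal.
For a matrix, $\norm{\cdot}$ is the operator norm. Set
$$B_\rho = \{ g \in \SL_2(\R) : \norm{g-1} \leq \rho \}.$$
\end{notation}

The analysis is based on the following set of matrices,
which is found in Section~\ref{sec: generators}.
Call a sequence $(s_1,\ldots,s_n)$ {\em reduced} if $s_i \neq s_{i+1}$ for all $i$.
The {\em value} of a sequence of invertible matrices is the alternating product
$s_1^{-1} s_2 s_3^{-1} s_4 \cdots$.

\begin{lemma}
\label{lem: generators}
There is a set $S$ of $2 \times 2$ integer matrices of determinant $p$ such that
\begin{enumerate}
\item \label{itm: many} $|S| \geq \kappa \eps^4 p$, where $0<\kappa \leq 1$ is universal,
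\item \label{itm: close} $s^{-1} t \in B_\eps$ for all $s,t \in S$, and
\item \label{itm: free} no reduced sequence in $S$ of positive even length has value $1$.
\end{enumerate}
\end{lemma}

A matrix $g = \mat{a}{b}{c}{d} \in \SL_2(\R)$ acts on the line by
$$\ol g(x) = \frac{ax+b}{cx+d}, \qquad \ol g'(x) = \frac{1}{(cx+d)^2}.$$
If $g \in B_\rho$ with $\rho \leq 1/100$, then for all $x \in [0,1]$,
\begin{align}
\label{eqn: near id}
|cx+d-1| \leq 2\rho, \qquad |\ol g(x) - x| \leq 5 \rho, \qquad |\ol g'(x) - 1| \leq 5\rho .
\end{align}

\begin{con}
Let $\g$ be the set of all matrices in $B_\eps$ with entries in $\Z/p$.
Let $J = \lceil 5 \eps p \rceil$ and $\tau = J/p$, so that $5\eps \leq \tau \leq 6\eps$.
By \eqref{eqn: near id}, the maps in
$$\Phi = \{ \ol g : g \in \g\} \cup \{ x \mapsto x + j/p \ : \ j \in \Z, \ |j| \leq J \}$$
send $[0,1]$ into $[-\tau,1+\tau]$. Rescale them to get maps from $[0,1]$ to itself:
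$$\Psi = \left\{ \frac{\phi + \tau}{1+2\tau} : \phi \in \Phi \right\}.$$
\end{con}

The set $S$ plays no part in the construction.
The maps in $\Psi$ are smooth and strictly increasing, and have rational coefficients.
By \eqref{eqn: near id}, they satisfy
$$\norm{\psi-\id}_\infty \leq 2\tau \leq 20\eps
\quad \text{and} \quad
\norm{\psi'-1}_\infty \leq 5\eps + 2\tau \leq 20\eps.$$
Theorem~\ref{thm: main} is therefore the case $\eps = \eta/20$ of the next statement.

\begin{thm}
\label{thm: expansion}
If $A \subset [0,1]$ is measurable and $|A| \leq 1/2$, then $|\Psi(A)| \geq (1+4\eps)|A|$.
\end{thm}

We deduce this from a restricted spectral gap. The formula
$$(T_g f)(\ol g(x)) = |cx+d| \, f(x)$$
defines a unitary representation of $\SL_2(\R)$ on $L^2(\R)$.
Let $\nu$ be the distribution of $s^{-1}t$, for $s,t$ independent and uniform in $S$.
It is symmetric, and it is supported on $\g$ since $ps^{-1}$ is an integer matrix. So
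$$T = \sum_g \nu(g) T_g$$
is self-adjoint and has norm at most one.

Let $\I_k$ be the partition of $[0,1]$ into $p^k$ equal intervals.
Regard $L^2[0,1]$ as a subspace of $L^2(\R)$.
For $f \in L^2[0,1]$, let $E_k f$ be the function obtained by averaging $f$ over each interval of $\I_k$,
and put
$$\f_k = \{ f \in L^2[0,1] : E_k f = 0 \}.$$

\begin{thm}
\label{thm: gap}
Every $f \in \f_1$ satisfies $\norm{Tf}_2 \leq 2 p^{-1/36} \norm{f}_2$.
\end{thm}

Section~\ref{sec: gap} contains the proof.

\begin{proof}[Proof of Theorem~\ref{thm: expansion}]
We may assume $|A|>0$. It suffices to show
\begin{align}
\label{eqn: phi expands}
|\Phi(A)| \geq (1+3\tau)|A|,
\end{align}
because $|\Psi(A)| = |\Phi(A)|/(1+2\tau)$ and $(1+3\tau)/(1+2\tau) \geq 1+4\eps$.

{\bf Case one:} $|A \cap I| \geq \frac34 |I|$ for some $I \in \I_1$.
Here the translations suffice.
For $x \in [0,1/p)$, let $A_x = \{ n \in \Z : x + n/p \in A\}$.
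The set of $x$ with $A_x \neq \emptyset$ has measure at least $3/(4p)$.
For each such $x$, the set $A_x + \{-J,\ldots,J\}$ has at least $|A_x| + 2J$ elements.
Integrating over $x$,
$$|\Phi(A)| \geq |A| + 2J \cdot \frac{3}{4p} = |A| + \frac{3\tau}{2} \geq (1+3\tau)|A| .$$

{\bf Case two:} $E_1 \one_A \leq 3/4$.
Then $\norm{E_1 \one_A}_2^2 = \ip{E_1 \one_A}{\one_A} \leq \frac34 |A|$.
The function $\one_A - E_1 \one_A$ lies in $\f_1$ and has norm at most $|A|^{1/2}$.
By Theorem~\ref{thm: gap}, as $p$ is large,
$$\norm{T \one_A}_2 \leq \left( \sqrt{3}/2 + 2p^{-1/36} \right) |A|^{1/2} \leq 0.9 |A|^{1/2}.$$
On the other hand, for $g \in \g$,
$$\int T_g \one_A = \int_A \frac{dx}{|cx+d|} \geq \frac{|A|}{1.02}.$$
The function $T\one_A$ vanishes outside $\Phi(A)$, so Cauchy--Schwarz gives
$$|\Phi(A)| \geq \frac{\left( \int T \one_A \right)^2}{\norm{T\one_A}_2^2}
\geq \frac{|A|}{(1.02 \cdot 0.9)^2} \geq 1.18 |A| .$$
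Since $\tau \leq 0.06$, this proves \eqref{eqn: phi expands}.
\end{proof}

Discrete monotone expanders of every size follow as in \cite{BY}.
Cut $[0,1]$ into equal intervals $I_1,\ldots,I_n$,
and join $i$ on the left to $j$ on the right if $|\psi(I_i) \cap I_j|>0$ for some $\psi \in \Psi$.
By Theorem~\ref{thm: expansion}, any $m \leq n/2$ left vertices have at least $(1+4\eps)m$ neighbors.
The edges coming from one $\psi$ can be listed so that both $i$ and $j$ are non-decreasing.
As $1/2 < \psi' < 2$, each vertex lies on at most three of them.
Taking every third edge thus splits the list into three strictly increasing partial maps.

\section{Finding many generators}
\label{sec: generators}

For a $2 \times 2$ matrix $s$, let $\tilde s$ be its adjugate, so that $\tilde s s = \det s$.
The map $s \mapsto \tilde s$ is linear and preserves the norm,
being the transpose followed by conjugation by a rotation.
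In particular, $B_\rho^{-1} = B_\rho$.

The proof of property~\ref{itm: free} below is the classical action
on the tree of $p$-adic lattices \cite{Se,LPS}, written in terms of matrices.

\begin{proof}[Proof of Lemma~\ref{lem: generators}]
We first find many small matrices of determinant $p$.
Let $M = \lceil \sqrt p \, \rceil$.
The number of coprime pairs $(a,c) \in \{1,\ldots,M\}^2$ is at least
$M^2 (1 - \sum_{q \geq 2} q^{-2}) > M^2/3$,
so at least $M^2/6$ of them have $a > M/6$.
For each of these, choose $0 \leq b < a$ with $bc \equiv -p \pmod a$, and let
$$d = \frac{p+bc}{a} \leq 6M + M .$$
This gives at least $p/6$ integer matrices with $ad-bc=p$ and entries in $[0,14\sqrt p]$.

Cut $[0,14\sqrt p]^4$ into $\lesssim \eps^{-4}$ cubes of side at most $\eps \sqrt p/56$.
Let $S$ consist of the matrices above that lie in the most popular cube.
Property~\ref{itm: many} follows. For $s,t \in S$,
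$$\norm{s-t} \leq \frac{\eps \sqrt p}{28}
\quad \text{and} \quad
\norm{s^{-1}} = \frac{\norm{s}}{p} \leq \frac{28}{\sqrt p}.$$
Hence both $s^{-1}t$ and $ts^{-1}$ lie in $B_\eps$, which gives property~\ref{itm: close}.

The only integer matrix in $B_\eps$ is the identity.
So for $s \neq t$ in $S$, the matrices $\tilde s t = p s^{-1}t$ and $t \tilde s = p t s^{-1}$
are non-zero modulo $p$.
Now let $(s_1,\ldots,s_{2r})$ be reduced, with $r \geq 1$ and value $g$. Then
$$p^r g = \tilde s_1 s_2 \tilde s_3 \cdots s_{2r} .$$
Every factor has determinant $p$, and so has rank exactly one modulo $p$.
Write the $i$th factor modulo $p$ as $x_i y_i^{\mathsf T}$, with $x_i,y_i$ non-zero vectors in $\mathbb{F}_p^2$.
Adjacent factors have non-zero product, so $y_i^{\mathsf T} x_{i+1} \neq 0$ for all $i<2r$.
Therefore $p^r g$ is congruent to a non-zero multiple of $x_1 y_{2r}^{\mathsf T}$.
In particular $p^r g \not\equiv 0 \pmod p$, and $g \neq 1$.
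\end{proof}

\section{Restricted spectral gap via mixing}
\label{sec: gap}

Every $g \in \SL_2(\R)$ is uniquely a product $g = \omega_\theta h_{u,v}$,
where $\omega_\theta$ is the rotation by $\theta \in [0,2\pi)$ and
$$h_{u,v} = u^{-1/2} \mat{u}{v}{0}{1}, \qquad u>0, \ v \in \R .$$
In these coordinates, the (left and right invariant) Haar measure is
\begin{align}
\label{eqn: haar}
dg = \frac{d\theta \, du \, dv}{u}
\end{align}
(see, e.g., \cite{L}).
The group is three-dimensional, so $|B_\delta| \gtrsim \delta^3$ for $\delta \leq 1$.
Let $P_\delta = \one_{B_\delta}/|B_\delta|$,
let $\nu^{(\ell)}$ be the distribution of a product of $\ell$ independent samples from $\nu$,
and let
$$(\nu^{(\ell)} * P_\delta)(g) = \sum_h \nu^{(\ell)}(h) P_\delta(h^{-1}g).$$
The following theorem, proved in Section~\ref{sec: flat}, says that this density is almost flat.

\begin{thm}
\label{thm: flat}
If $\ell \geq 1$ and $\delta = p^{-2\ell/3}$, then
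$\norm{\nu^{(\ell)} * P_\delta}_2 \lesssim p^{\ell/100}$.
\end{thm}

We combine it with a mixing inequality.
The computation behind the inequality is the one in Calder\'on's reproducing formula \cite{C}.

\begin{prop}
\label{prop: mixing}
For $F \in \f_k$, $H \in L^2(\R)$ and $R \geq 1$,
$$\int_{\norm{g} \leq R} |\ip{T_g F}{H}|^2 \, dg \lesssim R^2 p^{-k} \norm{F}_2^2 \norm{H}_2^2 .$$
\end{prop}

\begin{proof}
Write $\wh F(\xi) = \int F(x) e^{-2\pi i x \xi} dx$.
The primitive $U(x) = \int_{-\infty}^x F$ vanishes outside $[0,1]$ and at the endpoints of each $I \in \I_k$.
On $I$ we thus have $|U|^2 \leq p^{-k} \int_I |F|^2$, and so $\norm{U}_2 \leq p^{-k} \norm{F}_2$.
Since $\wh F(\xi) = 2\pi i \xi \wh U(\xi)$,
\begin{align}
\label{eqn: high freq}
\int |\wh F(\xi)|^2 \frac{d\xi}{|\xi|} = 2\pi \int |\wh F| |\wh U| \leq 2\pi p^{-k} \norm{F}_2^2 .
\end{align}

Fix $\theta$, and let $G = T_{\omega_\theta}^{-1} H$.
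For $g = \omega_\theta h_{u,v}$ we have
$$\ip{T_g F}{H} = \ip{T_{h_{u,v}} F}{G}
= \int \sqrt u \, \wh F(u\xi) \ol{\wh G(\xi)} e^{-2\pi i v \xi} \, d\xi .$$
By Plancherel's theorem in the variable $v$, and then by \eqref{eqn: high freq},
$$\int_0^\infty \!\! \int_\R |\ip{T_g F}{H}|^2 \, \frac{dv \, du}{u^2}
= \int_\R |\wh G(\xi)|^2 \int_0^\infty |\wh F(u\xi)|^2 \, \frac{du}{u} \, d\xi
\leq 2\pi p^{-k} \norm{F}_2^2 \norm{H}_2^2 .$$
If $\norm{g} \leq R$ then $\sqrt u \leq R$, so the density $1/u$ in \eqref{eqn: haar} is at most $R^2/u^2$.
Integrating over $\theta$ completes the proof.
\end{proof}

Flatness and mixing together handle functions that live at a single scale.

\begin{claim}
\label{clm: one scale}
Let $k \geq 1$, and let $F \in \f_k$ be constant on each interval of $\I_{k+1}$. Then
$$\norm{T^{9k} F}_2 \leq p^{-k/3} \norm{F}_2 .$$
\end{claim}

\begin{proof}
Assume $\norm{F}_2=1$. Set $\ell = 9k$, $\delta = p^{-6k}$ and $\mu = \nu^{(\ell)} * P_\delta$.

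First, elements $g \in B_\delta$ hardly move $F$.
Let $I \in \I_{k+1}$.
By \eqref{eqn: near id}, the function $T_g \one_I$ is supported on an interval
whose endpoints are within $5\delta$ of those of $I$,
and there it differs from $1$ by at most $2\delta$.
So $\norm{T_g \one_I - \one_I}_2 \lesssim \delta^{1/2}$.
Writing $F = \sum_I a_I \one_I$, we have $\sum_I |a_I| = p^{k+1} \norm{F}_1 \leq p^{k+1}$. Hence
\begin{align}
\label{eqn: smoothing}
\norm{T_g F - F}_2 \lesssim p^{k+1} \delta^{1/2} \leq p^{-k} \qquad (g \in B_\delta).
\end{align}

Now let $H$ be a unit vector in $L^2(\R)$. By the definition of $\mu$,
$$\int \mu(g) \ip{T_g F}{H} dg = \int P_\delta(g) \ip{T^\ell T_g F}{H} dg .$$
By \eqref{eqn: smoothing}, the right side differs from $\ip{T^\ell F}{H}$ by $\lesssim p^{-k}$.
On the support of $\mu$ we have $\norm{g} \leq (1+\eps)^\ell (1+\delta) \leq 2^\ell$.
Bounding the left side by Cauchy--Schwarz, Theorem~\ref{thm: flat} and Proposition~\ref{prop: mixing}, we get
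$$\left| \ip{T^\ell F}{H} \right| \lesssim p^{-k} + p^{\ell/100} \cdot 2^\ell p^{-k/2}
\lesssim \left( 2^9 p^{-0.41} \right)^k .$$
The claim follows, as $p$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: gap}]
Let $\lambda = p^{-1/36}$, and let $\Pi$ be the spectral projection of $T$
for the set $\{t \in \R : |t| > \lambda\}$.
For every $F \in L^2(\R)$ and $\ell \geq 1$, the spectral theorem gives
\begin{align}
\label{eqn: spectral}
\norm{TF}_2 \leq \lambda \norm{F}_2 + \norm{\Pi F}_2
\qquad \text{and} \qquad
\norm{\Pi F}_2 \leq \lambda^{-\ell} \norm{T^\ell F}_2 .
\end{align}
Let $f \in \f_1$. Since $E_1 f = 0$ and $E_k f \to f$ in $L^2$,
$$f = \sum_{k \geq 1} F_k, \qquad F_k = E_{k+1} f - E_k f .$$
Each $F_k$ is an orthogonal projection of $f$ and satisfies the assumptions of Claim~\ref{clm: one scale}.
Apply the second inequality in \eqref{eqn: spectral} to $F_k$, with $\ell = 9k$:
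$$\norm{\Pi f}_2 \leq \sum_{k \geq 1} \lambda^{-9k} p^{-k/3} \norm{F_k}_2
\leq \sum_{k \geq 1} p^{-k/12} \norm{f}_2 \leq \lambda \norm{f}_2,$$
as $p$ is large.
The first inequality in \eqref{eqn: spectral} now gives $\norm{Tf}_2 \leq 2\lambda \norm{f}_2$.
\end{proof}

\section{Flatness via counting}
\label{sec: flat}

Theorem~\ref{thm: flat} follows from two counts.
The first bounds the number of rational matrices near the identity,
and the second bounds the probability that the walk ends at any one of them.
We use the divisor bound \cite[Theorem 315]{HW}:
the number $\dv(n)$ of positive divisors of $n \geq 1$ satisfies
\begin{align}
\label{eqn: divisor}
\dv(n) \lesssim n^{1/400} .
\end{align}

\begin{lemma}
\label{lem: count}
Let $D \geq 1$ be an integer and $0<\rho \leq 1$.
The number of matrices in $B_\rho$ with entries in $\Z/D$ is
$$\lesssim D^{1/200} (1+\rho D)(1+\rho^2 D).$$
\end{lemma}

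\begin{proof}
For such a matrix $g$, write
$$Dg = \mat{D+x}{y}{z}{D+w},$$
with $x,y,z,w$ integers of absolute value at most $\rho D$.
The condition $\det g = 1$ reads
$$D(x+w) = yz - xw .$$
It forces $|x+w| \leq 2\rho^2 D$.
So there are at most $(1+2\rho D)(1+4\rho^2 D)$ choices for $(x,w)$,
and each choice determines $yz$, an integer of absolute value at most $D^2$.
If $yz \neq 0$, this leaves at most $2\dv(|yz|) \lesssim D^{1/200}$ choices for $(y,z)$.

Count the matrices with $yz=0$ separately.
There are at most $1+4\rho D$ choices for $(y,z)$.
Since $(D+x)(D+w) = D^2$, there are at most $2\dv(D^2) \lesssim D^{1/200}$ choices for $(x,w)$.
\end{proof}

The measure $\nu^{(m)}$ is the distribution of the value of a uniform sequence in $S^{2m}$.
Read such a sequence from left to right, keeping a stack that is initially empty.
If the next letter equals the top of the stack, pop the top. Otherwise, push the letter.
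The stack, read from the bottom, is always reduced,
and its height has the same parity as the number of letters read.
A pop therefore cancels a factor against its inverse,
so the stack always has the same value as the part of the sequence read so far.
Call the final stack the {\em reduction} of the sequence.
The next lemma is a crude form of Kesten's estimate for walks on trees \cite{K}.

\begin{lemma}
\label{lem: tree}
Let $0 \leq r \leq m$ and $g \in \SL_2(\R)$.
The probability that a uniform sequence in $S^{2m}$ has value $g$ and a reduction of length $2r$
is at most $4^m |S|^{-m-r}$.
It is zero unless $g$ has entries in $\Z/p^r$.
\end{lemma}

\begin{proof}
The last assertion holds because $g$ must be a product of $r$ matrices of the form $s^{-1}t$.

At most one reduced sequence of length $2r$ has value $g$.
Indeed, suppose that $(s_i)$ and $(t_i)$ are two of them, and that they first differ at position $j$.
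Then $(s_{2r},\ldots,s_j,t_j,\ldots,t_{2r})$ is reduced and has value $g^{-1}g=1$,
contrary to Lemma~\ref{lem: generators}.

So the reduction is determined by $g$ and $r$.
A sequence with this reduction makes $m+r$ pushes and $m-r$ pops.
It is determined by the set of times at which it pops,
together with the $m-r$ letters that are popped.
There are thus at most $2^{2m} |S|^{m-r}$ such sequences, out of $|S|^{2m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: flat}]
Let $m = 2\ell$, so that $\delta^3 = p^{-m}$. As $p$ is large, $3\delta \leq 1$.
If $hB_\delta$ meets $h'B_\delta$, then $h^{-1}h' \in B_\delta B_\delta^{-1} \subset B_{3\delta}$.
Since $\nu$ is symmetric,
\begin{align}
\label{eqn: collision}
\norm{\nu^{(\ell)} * P_\delta}_2^2
= \sum_{h,h'} \nu^{(\ell)}(h) \nu^{(\ell)}(h') \frac{|hB_\delta \cap h'B_\delta|}{|B_\delta|^2}
\leq \frac{\nu^{(m)}(B_{3\delta})}{|B_\delta|}
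\lesssim p^m \nu^{(m)}(B_{3\delta}).
\end{align}
For $0 \leq r \leq m$ we have $\delta \leq p^{-r/3}$.
By Lemma~\ref{lem: count}, the number of matrices in $B_{3\delta}$ with entries in $\Z/p^r$ is
$$\lesssim p^{r/200} \cdot p^{2r/3} \cdot p^{r/3} \leq p^{m/200} p^r .$$
Now use Lemma~\ref{lem: tree} and the bound $|S| \geq \kappa \eps^4 p$:
$$p^m \nu^{(m)}(B_{3\delta})
\lesssim 4^m p^{m/200} \sum_{r=0}^m \left( \frac{p}{|S|} \right)^{m+r}
\leq p^{m/200} \left( \frac{8}{\kappa^2 \eps^8} \right)^m
\leq p^{m/100},$$
where the last step holds because $p \geq \eps^{-C_0}$.
Substituting in \eqref{eqn: collision} and taking square roots proves the theorem.
\end{proof}

\end{document}
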